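\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\sA}{\mathscr A}
\newcommand{\sB}{\mathscr B}
\newcommand{\sC}{\mathscr C}
\newcommand{\sD}{\mathscr D}
\newcommand{\sE}{\mathscr E}
\newcommand{\sV}{\mathscr V}
\newcommand{\sW}{\mathscr W}
\newcommand{\sX}{\mathscr X}
\newcommand{\sY}{\mathscr Y}
\newcommand{\sZ}{\mathscr Z}
\newcommand{\ps}[1]{[\![#1]\!]}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\sep}{sep}

\newtheorem{thm}{Theorem}[section]
\newtheorem{ppn}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
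\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{A Lefschetz Theorem for the Eigencurve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $p\ge 11$ be a prime. We prove that the irreducible components of positive slope of the cuspidal $p$-adic eigencurve, of any tame level, are in bijection with the irreducible components of the big Hecke algebra. Each of them stays irreducible in every irreducible finite cover of the corresponding deformation space with fixed determinant. No hypothesis is made on the residual representation. In particular the eigencurve has finitely many components, and the two $p$-stabilizations of a nonordinary, non-CM eigenform lie on the same one.
\end{abstract}

\tableofcontents

\section{Introduction}

Gouv\^ea and Mazur \cite{GM} found that the families of modular forms of finite slope trace out an ``infinite fern'' in the deformation space of a residual Galois representation. Two arcs cross at a typical classical point, one for each $p$-stabilization. Coleman and Mazur \cite{CM} assembled these arcs into the eigencurve and asked whether it has finitely many irreducible components. Behind this lies a finer question (cf.\ \cite[\S3.6]{Ch}): when is one arc the analytic continuation of another?

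The question matters for Iwasawa theory. Building on work of Kisin, Pottharst \cite[\S4]{Po1} proposed to recover the eigencurve from the deformation space as a moduli space of triangulordinary filtrations, and to use these filtrations to spread Selmer groups over it. The filtrations and the Selmer sheaves now exist \cite{KPX,Po2}. Their applications, such as the parity theorem of \cite{PX}, carry information along an irreducible component. To know how far the information travels, one must know the components.

Hattori and Newton \cite{HN} showed that a component of finite degree is finite over weight space. The halo theorems of \cite{LWX,DY} describe the eigencurve near the boundary. The closest earlier work is that of Liu, Truong, Xiao and Zhao \cite{LTXZ}. For $p\ge11$, and for an irreducible residual representation that is reducible and very generic at $p$, they prove the ghost conjecture of Bergdall and Pollack \cite{BP}. They deduce that there are finitely many components, and that the nonordinary spectral curve is irreducible when a certain multiplicity is one. Wang \cite{Wang} treats some further cases that are reducible at $p$.

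Here we determine the components for all $p\ge11$ and all tame levels. Two arcs of positive slope continue one another exactly when they lie on the same component of the space of modular deformations. This includes the residual representations that are irreducible at $p$, or nongeneric, or globally reducible. We prove the stronger statement that the curve so obtained stays irreducible in finite covers, as an ample curve on a surface does by the theorem of Lefschetz. The precise result is Theorem \ref{main}.

The proof has the shape of a transcendence argument. Suppose that two components of the eigencurve lie on one component of the deformation space. The function equal to $1$ on the first and $0$ on the second has poles only at singular points, and we show that these are scarce. Siegel's lemma then gives a small Hecke operator that clears the poles. A Hartogs principle shows that the product is very close to a Hecke operator, and this contradicts a zero estimate derived from Izumi's theorem.

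Several ingredients are adapted from elsewhere. The polynomials $g_n$ of \S\ref{s-cuts} are ghost coefficients in the sense of \cite{BP}. The estimate in the Mahler basis and the Atkin--Lehner argument for its sharpness come from \cite{LWX}, and the use of coranks of minors comes from \cite{LTXZ}. The gluing in \S\ref{s-model} follows \cite{BrP}. The passage between twins in \S\ref{s-sen} is modeled on the ``ping pong'' of \cite{NT2}. The ghost conjecture itself is not used.

The paper is arranged as follows. In \S\ref{s-review} we fix notation, state the theorem and collect the known facts that we need. In \S\ref{s-local} we cut the eigencurve into pieces of small degree, bound the spectral projectors and count singular points. In \S\ref{s-global} we prove the approximation theorem and the zero estimate, deduce the main theorem and give its consequences.

\section{Review of the eigencurve}\label{s-review}

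Fix a prime $p\ge11$, an integer $N\ge1$ prime to $p$, and a finite extension $E/\Q_p$ with ring of integers $\cO$. We normalize $v(p)=1$. Irreducible means geometrically irreducible, and we enlarge $E$ when convenient. Points may be Berkovich points, and the points over a weight are those of the geometric fiber. The letter $c$ denotes a positive constant that may change from line to line.

\subsection{Definitions and the main theorem}

Let $\T$ be the big Hecke algebra over $\cO$ of the cusp forms of level $\Gamma_1(N)$ and all weights $\ge2$, topologically generated by the $T_\ell$ with $\ell\nmid Np$. It is reduced, complete, semilocal and Noetherian. Let $\sX$ be its rigid generic fiber. A point $x\in\sX$ has a semisimple Galois representation $V_x$, which we normalize homologically. Let $\sE\subset\sX\times\mathbb G_m$ be the reduced cuspidal eigencurve, and write $U=U_p$ for the second coordinate. The locus $\sE^+$ of positive slope is open and closed, and its complement is finite over weight space.

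The space $\sW$ of characters of $\Z_p^\times$ acts on $\sX$ by twisting. Let $\sW^0$ be its identity component. Since $p$ is odd, every irreducible component $X$ of $\sX$ is a product $X^0\times\sW^0$, where $X^0\subset X$ is the locus on which $\det V_x$ is tamely ramified at $p$. By a \emph{finite cover} of $X^0$ we mean the generic fiber of a finite $\T$-algebra, with image $X^0$.

\begin{thm}\label{main}
The following claims hold.
\begin{enumerate}
\item Each irreducible component of $\sE^+$ maps into a unique irreducible component of $\sX$. This is a bijection between the two sets of components.
\item Let $C$ correspond to $X$, and let $Y^0\to X^0$ be an irreducible finite cover. Then $C\times_{X^0}Y^0$ has exactly one irreducible component of dimension one.
\end{enumerate}
\end{thm}

The proof is completed in \S\ref{s-proof}. We need one fact about $\sX$.

\begin{lem}\label{dim}
At a non-CM classical point of level $N$ and weight $\ge2$, the tangent space of $\sX$ has dimension at most $3$. In particular $\dim\sX\le3$.
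\end{lem}

\begin{proof}
The tangent space embeds in $H^1(G_{\Q,Np},\ad V_x)$. One has $H^1_f(\Q,\ad V_x)=0$ by Newton and Thorne \cite{NT1}. The local components are generic, so all the local groups $H^2$ vanish. Thus the tangent space embeds in $H^1(\Q_p,\ad V_x)/H^1_f$, which has dimension $3$. Classical points are Zariski dense, and the CM points lie on finitely many surfaces.
\end{proof}

\subsection{Classical points}

For $k\in\Z$ and a character $\psi$ of finite order, the weight $(k,\psi)$ is $z\mapsto z^{k+1}\psi(z)$. So $k$ is one less than the usual weight. We use the following facts, in any tame level (see \cite{Co2,CM}).

\begin{itemize}
\item[(C1)] For $k\ge1$, overconvergent cusp forms of weight $(k,\psi)$ and slope $<k$ are classical cusp forms. At such a point, if it is new at $p$, the eigencurve is \'etale over weight space. Indeed the generalized eigenspace consists of the oldforms of one newform, and these deform along the family through that newform.
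\item[(C2)] If moreover $\psi\ne1$, then the point $x$ is new at $p$ and is determined by $V_x$. It has a \emph{twin}, of weight $(k,\psi^{-1})$ and slope $k-v(U(x))$, with representation $V_x\otimes\psi^{-1}$.
\item[(C3)] For $k\ge1$, the operator $\theta^k$ takes a point of weight $(-k,\psi)$ to one of weight $(k,\psi)$. It twists by $z^k$ and raises the slope by $k$.
\end{itemize}

\subsection{Weight space}

Fix a component $W$ of weight space. Put $u=1+p$ and use the coordinate $w=\chi(u)/u-1$ on $W$. Let $\Lambda=\cO\ps w$, and put $w_k=u^k-1$ for $k\in\Z_p$. Let $\cK$ be the set of $k\ge1$ with $(k,1)\in W$. It is a progression with difference $p-1$.

For $y\in W$ write $v_y$ for the valuation at $y$, and put
\[
\rho_k(y)=v_y(w-w_k)-1 .
\]
Let $\sB$ be the disc $v(w)\ge1$ and $\eta$ its Gauss point. The \emph{halo} is $W\setminus\sB$. Let $y_{k,\rho}$ be the Gauss point of the disc $\rho_k\ge\rho$.

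For $y\in\sB$ and $\rho>0$, the set of $k\in\Z_p$ with $\rho_k(y)\ge\rho$ is empty or a coset of $p^{\lceil\rho\rceil}\Z_p$. Let $\nu_y(\rho)$ be its measure, and put
\[
\beta(y)=\frac{p-1}{p}\Big(1+\int_0^\infty\nu_y(\rho)\,d\rho\Big)\in[1-1/p,\,1].
\]

\begin{lem}\label{BW}
Let $f\in\Lambda$ and $B\ge2$. If $v(f(w_k))\ge B$ for all $k\in\cK$, then $v_y(f)\ge\beta(y)B-O(\log B)$ for all $y\in\sB$.
\end{lem}

\begin{proof}
Write $f=\sum a_i\prod_{0\le l<i}(w-w_l)$ with $a_i\in\cO$. These products are orthogonal on $p\Z_p$, with norms $|p^ii!|$. So $v(a_i)\ge\max(0,B-ip/(p-1))$. At $y$, the $i$th product has valuation at least $i+\int\lfloor i\nu_y\rfloor=ip\beta(y)/(p-1)-O(\log(i+2))$.
\end{proof}

Say that $Q=\sum q_dt^d\in\Lambda\ps t$ has \emph{type} $\mu$ if $v(q_d(w_k))\ge d^2/2\mu-O(d+1)$, uniformly for $k\in\cK$. Put $v_{y,s}(Q)=\min_d(v_y(q_d)-sd)$. For $y\in\sB$ and $s\ge0$, the lemma gives
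\begin{equation}\label{e-type}
v_{y,s}(Q)\ge-\mu s^2/2\beta(y)-O(s+1).
\end{equation}
If the hypothesis is weakened by an additive constant, then the conclusion is weakened by at most the same constant.

\subsection{Katz expansions}

Put $M=5N^2$, and let $\sC$ be the reduced cuspidal eigencurve of tame level $M$ over $W$. It contains $\sE|_W$ as a union of components. Let $P_0\in\Lambda\ps t$ be the Fredholm series of $U$ on overconvergent cusp forms of level $M$. Define $\mu$ by $\dim S_{k+1}(\Gamma_1(M)\cap\Gamma_0(p))=\mu k+O(1)$.

Multiplying a Katz basis by the Eisenstein family gives a set $\{b\}\subset\Lambda\ps q$ that is linearly independent modulo the maximal ideal of $\Lambda$ \cite{Co1,CM}. Let $|b|$ be the power of $E_{p-1}$ in the denominator of $b$. Each positive value of $|b|$ occurs $\mu(p-1)/(p+1)$ times. The overconvergent cusp forms of a given weight are the series $f=\sum c_bb$ for which $\|f\|_\tau=\sup|c_b|p^{\tau|b|}$ is finite for some $\tau>0$. For all small $\tau$ one has, uniformly on $\sB$,
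\begin{equation}\label{e-U}
\|Uf\|_{p\tau}\le p\|f\|_\tau .
\end{equation}
We fix such a $\tau$.

\begin{lem}\label{wan}
The series $P_0$ has type $\mu$. There is an integer $\alpha_0$ with the following property. For every $b$ and every product $T$ of operators $T_\ell$, the series
\[
P_0(t)\sum_{a\ge0}a_1(TU^{a+\alpha_0}b)\,t^a\in\Lambda\ps t
\]
satisfies the bound defining type $\mu$, uniformly in $b$ and $T$, with an additive loss of $\tau|b|$.
\end{lem}

\begin{proof}
By continuity we may take $k$ large. At $w_k$, replace the Eisenstein family by the power of $E_{p-1}$ of the same weight. In the new basis we still have $\|b\|_\tau\le p^{\tau|b|}$, by \cite[Theorem C]{KR}. Moreover \eqref{e-U} now holds for all radii up to $1/(p+1)$, uniformly in $k$ \cite[Lemmas 2.1 and 3.1]{Wan}.

Rescale the basis for the radius $1/(p+1)$. The $i$th row of $U$ then has valuation at least $i/\mu-O(1)$. For a suitable $\alpha_0$, the coordinates of $U^{\alpha_0}b$ have valuation at least $-\tau|b|-O(1)$. The $d$th coefficient of $P_0$ is a sum of minors of size $d$. That of the second series is a sum of such minors, each multiplied by a coordinate of $U^{\alpha_0}b$ and by an integral value of $a_1\circ T$.
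\end{proof}

For $x\in\sE^+|_W$, let $f_x=\sum_{(n,N)=1}a_n(x)q^n$. This is an overconvergent eigenform of tame level $M$.

\begin{lem}\label{coord}
There are $G_b\in\T\ps U$ such that $f_x=\sum G_b(x)b$ for all such $x$. If $x$ lies over $\eta$, then $v(G_b(x))\ge2\tau|b|-O(1+v(U(x)))$.
\end{lem}

\begin{proof}
On any finite subset of the basis, the $b$th coordinate agrees with a finite $\Lambda$-linear combination of Fourier coefficients. On the $f_x$, that combination is given by an element of $\T[U]$. Let $G_b$ be a limit point of these elements in the compact ring $\T\ps U$.

For the bound, use $\|f_x\|_0=1$, \eqref{e-U} and convexity:
\[
\|f_x\|_{2\tau}\le p|U(x)|^{-1}\|f_x\|_{2\tau/p}\le p|U(x)|^{-1}\|f_x\|_{2\tau}^{1/p}.\qedhere
\]
\end{proof}

\section{Slopes and singularities}\label{s-local}

This section concerns $\sC$. The results needed later are the bound on projectors in Lemma \ref{proj}, the density statement in Corollary \ref{dense}, and the count of singular points in Proposition \ref{count}.

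\subsection{A free model}\label{s-model}

Let $K=\GL_2(\Z_p)$, let $I$ be the upper Iwahori subgroup, and let $\Pi=\left(\begin{smallmatrix}0&1\\p&0\end{smallmatrix}\right)$. Let $H$ be the completed first homology of the open modular curves of tame level $\Gamma_1(M)$. Some central element $p^e$ acts trivially on $H$.

The group $\GL_2(\Q_p)/p^{e\Z}$ is the amalgam of the compact groups $\Gamma'=\langle K,p\rangle$ and $\Gamma''=\langle I,\Pi\rangle$. Choose finite free modules over $\cO\ps{\Gamma'}$ and $\cO\ps{\Gamma''}$ that surject onto $H$ and have the same large rank over $\cO\ps{\Gamma'\cap\Gamma''}$. By the uniqueness of projective covers and Krull--Schmidt, they are isomorphic over this ring, compatibly with the surjections. They therefore glue to a $\GL_2(\Q_p)$-module $F$ with an equivariant surjection onto $H$. It is free of some rank $m_0$ over $\cO\ps K$. It has an $\cO\ps I$-basis of $m=(p+1)m_0$ elements that is permuted by $\Pi$.

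In weight $\chi$, let matrices act on functions on $\Z_p$ by
\[
(f|\gamma)(z)=\chi(cz+d)(cz+d)^{-2}f\Big(\frac{az+b}{cz+d}\Big).
\]
The $I$-equivariant maps from $F$ to such functions are $m$-tuples of functions. They carry an operator $U$, with Fredholm series $P=\sum c_dt^d\in\Lambda\ps t$, as in \cite{LWX,LTXZ}. We use three properties.

\begin{itemize}
\item[(P1)] In the basis $\binom zi$, the entry of $U$ in a row of degree $i$ and a column of degree $i'$ lies in $(p,w)^{\max(0,\,i-\lfloor i'/p\rfloor)}$ \cite[Proposition 3.14]{LWX}. Hence $c_d\in(p,w)^{\lambda(d)}$, where $\lambda(d)$ is the sum of the $d$ smallest of the numbers $i-\lfloor i/p\rfloor$, each listed $m$ times.
\item[(P2)] At $w_k$ with $k\in\cK$, the polynomials of degree $<k$ are stable under $U$. On them $\Pi$ defines an operator $\mathrm{AL}$ that sends degree $i$ to degree $k-1-i$. One has $\mathrm{AL}^2=\varepsilon p^{k-1}$, where $\varepsilon$ is a central operator of finite order. The operator $U+\mathrm{AL}$ factors through the trace to level $K$, so it has rank at most $m_0k$. Hence $U^2=\varepsilon p^{k-1}$ on a subspace of dimension at least $mk-2m_0k=(p-1)m_0k$.
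\item[(P3)] In weight $(k,\psi)$ with $\psi$ of conductor $p^2$, the functions that are polynomial of degree $<k$ on each coset of $p\Z_p$ form a stable subspace of dimension $mpk$. The Atkin--Lehner operator matches its slopes $s$ with the slopes $k-s$ on the corresponding space of weight $(k,\psi^{-1})$ for a twist of $F$ \cite[\S3]{LWX}.
\end{itemize}

\begin{lem}\label{model}
One has $P=P_0Q$ with $Q$ of type $m-\mu$.
\end{lem}

\begin{proof}
The open modular curve is homotopic to a graph. So $H$ is a second syzygy of $\cO\ps{I/(I\cap\SL_2)}$ over $\cO\ps I$. The group $I\cap\SL_2(\Z_p)$ has cohomological dimension $3$, so $F'=\ker(F\to H)$ is projective over $\cO\ps I$.

Let $k\in\cK$ be at least $2$, and let $L$ be the space of polynomials over $E$ of degree $<k$. The group $I\cap\SL_2(\Z_p)$ has no cohomology in $L$. We obtain a $U$-equivariant exact sequence
\[
0\to H^1(\Gamma_1(M)\cap\Gamma_0(p),L)\to\Hom_I(F,L)\to\Hom_I(F',L)\to0 .
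\]
The first term consists of two copies of the cusp forms and a space of bounded dimension.

Decompose $F'$ into indecomposable projectives, which are cut out by characters of the finite torus. The last term then has a monomial basis with $(m-2\mu)i+O(1)$ elements of degree $<i$. A row of degree $i$ of $U$ is divisible by $p^i$. So the characteristic polynomial on this term satisfies the bound of type $m-2\mu$, uniformly in $k$.

Modulo $p^k$, both $P$ and $P_0$ agree at $w_k$ with the characteristic polynomials on the classical subspaces. Types add under products. So $P/P_0$ satisfies the bound of type $m-\mu$ at $w_k$ modulo $p^k$. Now approximate any $k\in\cK$ $p$-adically by large elements of $\cK$.
\end{proof}

The exact sequence respects $\varepsilon$. Thus $\varepsilon$ is a locally constant root of unity on $\sC$, and at each point of $\sC$ the pair $(U,\varepsilon)$ is a pair of eigenvalues of the model.

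\subsection{Cutting the spectrum}\label{s-cuts}

Call a positive multiple $n$ of $p$ \emph{admissible} if no $k\in\cK$ has $|k-2n|\le1$. Consecutive admissible integers differ by at most $3p$. Let $\cK_n$ be the set of $k\in\cK$ with $(p+1)n/p<k\le(p+1)n$, and put
\[
m_n(k)=m_0\min\big((p+1)n-k,\ pk-(p+1)n\big),
\]
\[
g_n=\prod_{k\in\cK_n}(w-w_k)^{m_n(k)},\qquad
\sigma_n=\prod_{k\in\cK_n}(w-w_k)^{\sgn(k-2n)} .
\]
The set $\cK_n$ has $n/p$ elements below $2n$ and $n$ elements above. Summing the two progressions gives
\begin{equation}\label{e-deg}
\deg\sigma_n=n-n/p,\qquad \deg g_n=m(p-1)n^2/2p=\lambda(mn).
\end{equation}
Let $\sA_n\subset W$ be the region where $\rho_k\le|k-2n|/8$ for all $k\in\cK_n$. It is connected and contains $\eta$ and the halo. At a weight in $\sA_n$, say that an eigenvalue is \emph{below} $n$ if its valuation is less than that of $\sigma_n$. We also count $0$ as admissible, with $\cK_0$ empty and $\sigma_0=1$.

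\begin{ppn}\label{cut}
For admissible $n>0$ there is an integer $d_n$, with $|d_n-mn|\le m$, such that the following hold at every $y\in\sA_n$.
\begin{enumerate}
\item Exactly $d_n$ eigenvalues of the model are below $n$, and their product has the same valuation as $g_n\sigma_n^{d_n-mn}$.
\item For $s=v_y(\sigma_n)$, one has $v_{y,s}(P)=v_y(g_n)-smn$.
\end{enumerate}
\end{ppn}

\begin{proof}
Put $c'_d=c_d/(g_n\sigma_n^{d-mn})$. If $|d-mn|\le m$, let $\gamma_d$ be the coefficient of $w^{\lambda(d)}$ in $c_d$. Otherwise put $\gamma_d=0$. We show that $|c'_d-\gamma_d|<1$ on $\sA_n$ and that some $\gamma_d$ is a unit. The least such $d$ is then $d_n$.

By \eqref{e-deg}, one has $\lambda(d)\ge\deg(g_n\sigma_n^{d-mn})$, with equality exactly when $|d-mn|\le m$. So (P1) gives the congruence on the halo.

Apply (P3) with $k=n/p$, so that $v(w)=1/(p-1)$. The two sums of $mn$ slopes add up to $mnk$. By (P1), each is at least $\lambda(mn)/(p-1)=mnk/2$. So the Newton polygon meets its lower bound at $mn$, and some $\gamma_d$ is a unit.

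On $\sB$ we use the basis $z^i/i!$. For a finite set $S$ of basis vectors, let $\Delta_S$ be the principal minor of $U$. Sums over $S$ run over the degrees of its elements. Let $S_0$ be the set of vectors of degree $<n$.

We first bound $\Delta_S$ at $\eta$. The element of degree $i$ of either basis is a combination of the elements of degree $i'\le i$ of the other, with coefficients of valuation at least $-\lfloor(i-i')/(p-1)\rfloor$. Put $a_i=n/p+\lfloor(i-n)/(p-1)\rfloor$, so that $\lfloor(i-i')/(p-1)\rfloor\le a_i-a_{i'}$. The Cauchy--Binet formula and (P1) give
\[
v_\eta(\Delta_S)\ge\sum_S(i-a_i)-\max_{S'}\sum_{S'}(\lfloor i/p\rfloor-a_i).
\]
The last summand is $\ge0$ for $i<n$ and $\le0$ for $i\ge n$. So the maximum over all finite sets $S'$ is attained at $S_0$.

Next we bound the order of vanishing at $w_k$. Let $S_i$ be the number of elements of $S$ of degree $i$. By (P2), the submatrix has corank at least
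\[
\sum_{i<k}\big(S_i-\min(S_i,S_{k-1-i})\big)-m_0k\ \ge\ \sum_S\epsilon_k(i)-m_0k ,
\]
where $\epsilon_k(i)=\sgn(k-1-2i)$ for $i<k$, and $\epsilon_k(i)=0$ for $i\ge k$. So $\Delta_S$ vanishes to at least this order. For $S=S_0$ and $k\in\cK_n$, the right side is $m_n(k)$.

Now let $y\in\sB\cap\sA_n$. Put $e_i=i-a_i+\sum_{k\in\cK_n}\epsilon_k(i)\rho_k(y)$, so that $e_{n-1}=e_n=v_y(\sigma_n)$. Dividing $\Delta_S$ by its zeros and applying the maximum principle, we get
\[
v_y\big(\Delta_S/(g_n\sigma_n^{|S|-mn})\big)\ge\sum_{S\setminus S_0}(e_i-e_n)+\sum_{S_0\setminus S}(e_n-e_i).
\]
For $i=n+l$ or $i=n-1-l$ with $l\ge1$, the summand is at least $l-\lfloor l/(p-1)\rfloor-2\sum'\rho_k(y)$. Here $\sum'$ runs over the $k\in\cK_n$ on one side of $2n$ and within distance $2l+1\le3l$ of it. At most $1+3l/((p-1)p^{\lceil\rho\rceil})$ of these have $\rho_k\ge\rho$. Hence
\[
\textstyle\sum'\rho_k\le 3l/8+3l/(p-1)^2\le0.405\,l ,
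\]
and the summand is at least $0.09\,l$.

So only the sets $S$ that differ from $S_0$ in degrees $n-1$ and $n$ contribute to the reduction of $c'_d$. They have $|d-mn|\le m$. Their total contribution is analytic on all of $\sB$ and bounded by $1$, so it reduces to a polynomial $\bar f$ in $w/p$. The reduction of $c_d/p^{\lambda(d)}$ at $\eta$ is a polynomial of degree at most $\lambda(d)$, by (P1). It is also $\bar f$ times a monic rational function of degree $\lambda(d)$. Hence $\bar f$ is the constant $\bar\gamma_d$.
\end{proof}

A \emph{block} is an interval $B=[n,n')$ with admissible endpoints. It is \emph{minimal} if the endpoints are consecutive. Over $\sA_B=\sA_n\cap\sA_{n'}$, let $\sC_B$ be the part of $\sC$ that is below $n'$ and not below $n$. It is finite flat over $\sA_B$, of degree $O(n'-n)$. A component of $\sC$ that meets $\sC_B$ does so over every point of $\sA_B$.

For a point $x$ over the halo or over $\eta$, define its \emph{height} to be $\frac p{p-1}v(U(x))/v(w(x))$. Then $x\in\sC_B$ exactly when its height lies in $B$.

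Now let $r$ be a large integer, and put $j=p^{r-10}$. Whenever $r$ is in use, we consider only $k\in\cK$ with $k<p^r$ and only $n\le p^{r-2}$. Let $\sD_k$ be the open disc $\rho_k>r$. These discs are disjoint. Let $\sB_r$ be their complement in $\sB$. Call an admissible $n$ \emph{good} at $y$ if $\rho_k(y)\le|k-2n|/16$ for all $k\in\cK_n$.

\begin{lem}\label{good}
For $y\in\sB_r$, the integers good at $y$ occur with gaps $O(r^2)$.
\end{lem}

\begin{proof}
Choose $k_0$ with $\rho_{k_0}(y)$ maximal. Then $\rho_k(y)\le\min(r,v(k-k_0))$. So it suffices that $2n$ have distance at least $16i$ from $k_0+(p-1)p^i\Z$ for $1\le i\le r$.

The multiples of $2p$ form $(p-1)/2\ge5$ classes modulo $p(p-1)$. Admissibility excludes at most two classes, and the condition for $i=1$ excludes at most two. Take $L$ consecutive members of a remaining class. The other conditions exclude at most $\sum_{i=2}^r i(L/p^{i-1}+2)\le L/2+O(r^2)$ of them.
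\end{proof}

Counting the $k\in\cK_n$ with $\rho_k(y)\ge\rho$, and integrating over $\rho$, gives
\begin{equation}\label{e-sigma}
v_y(\sigma_n)=\beta(y)n+O(r)\qquad(y\in\sB_r).
\end{equation}

\subsection{Spectral projectors}

Let $\pi_B$ be the projector onto the part of the overconvergent cusp forms that belongs to $\sC_B$. For a function $f$ on the halo, let $v_\partial(f)$ be the infimum of the valuations of its Laurent coefficients.

\begin{lem}\label{proj}
Let $B=[n,n')$ and $a\ge0$, and let $T$ be as in Lemma \ref{wan}. Put
\[
f=a_1\big(T(U/\sigma_n)^aU^{\alpha_0}\pi_Bb\big).
\]
Then $v_\partial(f)\ge0$. Moreover $v_y(f)\ge-\tau|b|-O(n')$ if $y=\eta$, or if $n\ge j$ and $y\in\sA_B\cap\sB_r$.
\end{lem}

\begin{proof}
The function $m_n$, extended by zero, is piecewise linear with bounded slopes and three corners. Its sum over a progression with difference $h$ is therefore $h^{-1}\int m_n+O(h)$, and $\int m_n=(p-1)\deg g_n$. Apply this to the $k$ with $\rho_k(y)\ge\rho$, and integrate over $\rho\le r$. Since $p^r=O(n)$, we get $v_y(g_n)=\beta mn^2/2+O(n)$. At $\eta$ this holds for every $n$, by \eqref{e-deg}.

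Put $s=v_y(\sigma_n)$. Proposition \ref{cut} and \eqref{e-sigma} give $v_{y,s}(P)=-ms^2/2\beta+O(n)$. By Lemma \ref{model} and \eqref{e-type},
\[
v_{y,s}(P_0)\le-\mu s^2/2\beta+O(n).
\]
With Lemma \ref{wan}, this shows that the meromorphic function $a_1(T(1-tU)^{-1}U^{\alpha_0}b)$ has $v_{y,s}\ge-\tau|b|-O(n)$.

Expand this function in a Laurent series just inside the circle $|t\sigma_n|=1$. For $a\ge0$, the coefficient of $t^a$ is $a_1(TU^{a+\alpha_0}\pi b)$, where $\pi$ projects onto the part that is not below $n$. Subtracting the corresponding coefficient for $n'$ gives the second claim. (For $n=0$ the first coefficient is integral.)

At the Gauss point of the circle $v(w)=\epsilon<1$, every element of $\Lambda$ has valuation at least $\epsilon$ times its valuation at $\eta$. Also $v_{y,s}(P_0)\le0$. The same argument then gives a lower bound for $f$ that tends to $0$ with $\epsilon$. This is the first claim.
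\end{proof}

\subsection{Necks at the Steinberg points}\label{s-neck}

Fix $k\in\cK$ with $k\le p^{r-3}$, and an integer $R\ge r^{10}$. Put
\[
L_0=c_0R,\qquad L_1=\frac{p-1}{2(p+1)}k-c_0R,
\]
where $c_0$ is a large constant, and assume that $L_0<L_1$. We work over $\mathbb C_p$.

Call $n$ a \emph{cut} if it is good at $y_{k,r}$ and $|n-k/2|\ge16R$. Then $\sA_n$ contains the annulus $r<\rho_k\le4R$. If $k\notin\cK_n$, it contains all of $\sD_k$. Let $n_-$ be the last cut below $k/(p+1)$, and let $n_+$ be the first cut that is at least $pk/(p+1)$. So $\sC_{[n_-,n_+)}$ is finite over $\sD_k$. Choose a square root of each value of $\varepsilon p^{k-1}$, and put
\[
\xi=U/\sqrt{\varepsilon p^{k-1}},\qquad \phi=(\xi-\xi^{-1})/(w-w_k).
\]

The cuts divide $[n_-,n_+)$ into blocks. The central one has length $O(R)$, and the others have length $O(r^2)$. The \emph{position} of $[n,n')$ is $l=n-k/2$. For a cut strictly between $n_-$ and $n_+$, formula \eqref{e-sigma} gives $v(\sigma_n)=n-\rho_k\sgn l+O(r)$ on the annulus. So on the annulus, in a block other than the central one and the two end ones,
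\begin{equation}\label{e-phi}
v(\xi)=l-\rho_k\sgn l+O(r^2),\qquad v(\phi)=-|l|+O(r^2).
\end{equation}
In the end blocks the same holds with errors $O(R)$. In the central block, $v(\xi)=O(R)$ and $v(\phi)\ge-O(R)$.

\begin{ppn}\label{neck}
On each connected component of $\sC_{[n_-,n_+)}$ over the disc $\rho_k\ge R$, the function $\max(L_0,\min(L_1,-v(\phi)))$ is constant.
\end{ppn}

\begin{proof}
A point over $w_k$ with $\xi=\pm1$ is classical. It is new at $p$, because $U$ has complex absolute value $p^{(k-1)/2}$ there. By (C1) it is \'etale over $W$. So $\phi$ is a morphism to $\mathbb P^1$.

Suppose that on some component $-v(\phi)$ takes values on both sides of a rational $L\in(L_0,L_1)$. Then $\phi$ takes values in all but finitely many residue classes of valuation $-L$. Choose such a value $a$, attained away from $w_k$, for which $v(\phi-a)=\min(v(\phi),-L)$ at all the eigenvalues in $[n_-,n_+)$ of the model over $y_{k,r}$ and $y_{k,R}$. Let
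\[
f=\prod\big(\xi-\xi^{-1}-a(w-w_k)\big),
\]
where the product runs over the eigenvalues of the model in $[n_-,n_+)$. By (P2), $f$ vanishes at $w_k$ to order at least $(p-1)m_0k$. It has one more zero with $\rho_k\ge R$.

Choose cuts $a_\pm$ at positions $\pm L+O(r^2)$. By \eqref{e-phi}, at $y_{k,\rho}$ with $\rho=r$ or $R$,
\[
v(f)=\sum_{[n_-,a_-)}v(\xi)-\sum_{[a_+,n_+)}v(\xi)+(d_{a_+}-d_{a_-})(\rho+1-L)+O(r^4).
\]
By Proposition \ref{cut}, the main term is linear in $\rho$, with slope
\[
(d_{a_-}-m_0k)+(pm_0k-d_{a_+})+(d_{a_+}-d_{a_-})=(p-1)m_0k .
\]
The extra zero would add $R-r$ to the increase of $v(f)$ between the two points. This exceeds $O(r^4)$, a contradiction.
\end{proof}

We call the constant value the \emph{length} of the component. A component of length $L$ with $L_0<L<L_1$ is a \emph{neck}. On a neck, $\xi$ is a unit and equals $\pm1$ over $w_k$. By the maximum principle and \eqref{e-phi}, each irreducible component of a neck has points over $y_{k,R}$ at both of the positions $\pm L+O(r^2)$, and at no others.

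\begin{cor}\label{dense}
Let $C$ be a component of $\sC$ of positive slope. For every large $h$, it has a point over $\eta$ of height $h+O(\log^2h)$.
\end{cor}

\begin{proof}
If the heights on $C$ were bounded, then $C$ would have finite degree. It would then be finite over $W$, by \cite[Theorem 1.1]{HN}. The norm of $U$ would be a unit on $W$, so of constant valuation. This valuation tends to $0$ at the boundary, so $C$ would be ordinary.

So $C$ has a point of some large height $h$. Take $r=\lceil\log_ph\rceil+5$, $R=r^{10}$, and any $k\in\cK$ between $2.1h$ and $5h$. Then $C$ contains an irreducible component of a neck of length $k/2-h+O(r^2)$. Hence it has a point of height $k-h+O(r^2)$. Now iterate.
\end{proof}

\subsection{Discriminants}

Choose operators $\mathsf T_1,\dots,\mathsf T_g$ among the $T_\ell$ that topologically generate the big Hecke algebra of level $M$. For points $x,x'$ over the same weight, put $\delta(x,x')=\min_iv(\mathsf T_i(x)-\mathsf T_i(x'))$. This is also the minimum over all the $T_\ell$, so it is unchanged by twisting. For a minimal block $B$, let $\delta_B$ be the sum of $\delta(x,x')$ over the ordered pairs of distinct points of $\sC_B$ over $\eta$.

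\begin{lem}\label{scale}
There is an infinite set of integers $r$ along which $\delta_B\le j^{o(1)}$ for all minimal blocks $B\subset[0,p^r]$.
\end{lem}

\begin{proof}
The sum of the $\delta(x,x')$ over a fiber is the least valuation of a coefficient of the discriminant of $\sum\lambda_i\mathsf T_i$, where the $\lambda_i$ are indeterminates. The valuation of such a coefficient on the circle $v(w)=\epsilon$ is concave and nonnegative for $0<\epsilon\le1$.

Let $B=[n,n')$ and $k=n'/p$. Consider the weight $(k,\psi)\in W$, where $\psi$ has conductor $p^2$ and $\psi(u)$ is fixed. By concavity, $\delta_B$ is at most $p-1$ times the corresponding sum at this weight. There the points of $\sC_B$ have slope $<k$. By (C1) and (C2), they are classical and have distinct Hecke eigenvalues. We bound the sum in two ways.

First, by Sturm's bound, two of these points differ in some coefficient $a_i$ with $i=O(k)$ prime to $Mp$. The difference is an algebraic integer of degree $O(k^2)$, whose conjugates have size $k^{O(k)}$. So $\delta_B=O(k^4)$.

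Second, the twins of these points have height at most $3p$. In each weight disc, take the part of the eigencurve below a fixed admissible integer greater than $3p$. By (C1) and (C2), its discriminant has a nonzero coefficient. At $1+w=\psi(u)^{-1}u^k$, this coefficient is a nonzero analytic function of $k\in\Z_p$. So there are $\kappa_1,\dots,\kappa_t\in\Z_p$ with $\delta_B=O(1+\max_iv(k-\kappa_i))$.

Suppose that, for some $0<\epsilon<1$, every large $r$ admits a block with $\delta_B>p^{\epsilon r}$. By the first bound, its $k$ lies in $[p^{\epsilon r/5},p^r]$. Apply this to $r_i=r_0\lceil6/\epsilon\rceil^i$ for $0\le i\le t$, with $r_0$ large. We get $t+1$ distinct positive integers $k\le p^{r_t}$. By the second bound, each is congruent modulo $p^{r_t}$ to one of the $\kappa_i$. This is impossible.
\end{proof}

From now on, $r$ tends to infinity through this set. For a block $B=[n,n')$ of length $j^{o(1)}$, let $D_B$ be the discriminant on $\sC_B$ of
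\[
Y_B=\lambda_0U/\sigma_n+\sum\lambda_i\mathsf T_i .
\]
We choose $\lambda_i\in\Z_p$ so that $v_\eta(D_B)\le j^{o(1)}$. This is possible because points in different minimal blocks have different slopes, and because a polynomial of degree $d$ attains its Gauss norm on $\Z_p^{g+1}$ up to a factor $|d!|$.

Both $Y_B$ and $D_B$ are bounded by $1$. If $h$ is a function on the normalization of $\sC_B$ with $|h|\le1$, then
\begin{equation}\label{e-lagrange}
D_Bh\ \text{ is a polynomial in $Y_B$ with coefficients bounded by $1$ on $\sA_B$.}
\end{equation}

Let $\sA'_B$ be the affinoid of those $y\in\sB_r$ at which $n$ and $n'$ are both good. Its complement in $\sB$ is a disjoint union of open discs $\sD$. Let $s_\sD$ be the slope of $v(D_B)$ on entering $\sD$. The next lemma is a Harnack inequality.

\begin{lem}\label{harnack}
There is a bound $\Omega=j^{o(1)}$ with the following properties.
\begin{enumerate}
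\item One has $v_y(D_B)\le\Omega$ at every point $y=y_{k,\rho}$ of $\sA'_B$.
\item One has $v_\partial(D_B)+\sum_z\min(1,v(z))+\sum_\sD|s_\sD|\le\Omega$, where $z$ runs over the zeros of $D_B$ in the halo and in $\sA'_B$.
\end{enumerate}
\end{lem}

\begin{proof}
The region $\sA_B$ is defined by conditions $\rho_k\le e_k$, where $e_k$ is $|k-2n|/8$ or $|k-2n'|/8$. Thus $\sum1/e_k=O(r)$. Let $\sD$ be a residue disc at a point $y=y_{k_1,\rho}$ of $\sA'_B$. By the maximum principle,
\[
v(D_B)\ge v_y(D_B)\Big(1-\sum_{w_k\in\sD}\frac{\rho_k-\rho}{e_k-\rho}\Big)\quad\text{on }\sD\cap\sA_B .
\]
Since $\rho\le e_k/2$ for these $k$, the slope into $\sD$ is at least
\begin{equation}\label{e-barrier}
-v_y(D_B)\sum_{w_k\in\sD}2/e_k .
\end{equation}

Let $\varphi(\rho)$ be the value of $v(D_B)$ along the segment from $\eta$ to $y$. It is concave except at integers. At the integer $i$, its slope rises by at most $\omega_i\varphi(i)$, by \eqref{e-barrier}. Here $\omega_i$ is the sum of $2/e_k$ over the $k$ with $\rho_k(y)=i$. The slope with which it arrives at $\eta$ from the halo is at most $\varphi(0)$, by concavity.

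Hence $\max(\varphi,r\varphi')$ grows by a factor of at most $(1+1/r)(1+r\omega_i)$ between $i$ and $i+1$. The $k$ with $\rho_k(y)\ge2\log_pr$ lie in a progression with difference at least $r^2$. Apart from four of them, they contribute $O(1/r)$ to $\sum\omega_i$. The product of all the factors is therefore $r^{O(\log r)}=j^{o(1)}$. This proves (1).

Jensen's formula reads
\[
v_\partial(D_B)+\sum_z\min(1,v(z))+\sum_\sD s_\sD=v_\eta(D_B).
\]
By (1) and \eqref{e-barrier}, the negative $s_\sD$ add up to at least $-j^{o(1)}$. This proves (2).
\end{proof}

\subsection{Counting singular points}

Let $\tilde\cO$ be the structure sheaf of the normalization of $\sC$. Let $\mathcal Q$ be the sum of the stalks of $\tilde\cO/\cO_\sC$ at the points that lie over $\sA_n$ and below $n$, for some admissible $n\le p^4j$.

\begin{ppn}\label{count}
The space $\mathcal Q$ is finite dimensional, and the characteristic polynomial of $w$ on it has valuation at most $j^{1+o(1)}$ at $\eta$.
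\end{ppn}

\begin{proof}
We must count the dimensions of the stalks, with weights $\min(1,v(w))$. On $\sC_B$ they are bounded by the orders of the zeros of $D_B$.

Call a block \emph{short} if its length is at most the bound in Lemma \ref{good}. There are $j^{1+o(1)}$ short blocks. Choose an integer $\Omega=j^{o(1)}$, at least $r^5$, that serves for all of them in Lemma \ref{harnack}. Lemmas \ref{good} and \ref{harnack} dispose of the halo and of $\sB_r$.

It remains to treat the $O(j)$ discs $\sD_k$. For a short block $B$ with $y_{k,r}\in\sA'_B$, write $s(B,k)$ for the slope into $\sD_k$. Then
\begin{equation}\label{e-sum}
\sum_{B,k}|s(B,k)|\le j^{1+o(1)} .
\end{equation}
If $\sD_k\subset\sA_B$, then $s(B,k)$ is the number of zeros of $D_B$ in $\sD_k$. This accounts for the $k>p^{r-3}$. For the other $k$, it accounts for the blocks outside $[n_-,n_+)$.

Put $R=\Omega^2$. If $L_0\ge L_1$, then $k=O(R)$, and we apply Lemma \ref{harnack} to the single block $[n_-,n_+)$. Otherwise we use the cuts of \S\ref{s-neck}.

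\emph{The annulus $r<\rho_k\le2R$.} The function $v(D_B)$ is concave and nonnegative for $r\le\rho\le4R$. For a short block it is at most $\Omega<2R$ at $\rho=r$. So $D_B$ has at most $2\max(s(B,k),0)$ zeros in the annulus. The central block has $j^{o(1)}$ zeros there, for the same reason. For all blocks, $v(D_B)\le j^{o(1)}$ at $y_{k,R}$ and $y_{k,2R}$.

\emph{A bound for each length.} For points $x,x'$ over one weight, put
\[
\sep(x,x')=\min\big(\delta(x,x'),\ v(U(x)/U(x')-1)\big)
\]
if their slopes agree, and $\sep(x,x')=0$ if not. If they are distinct points of $\sC_B$, then $\sep(x,x')\le v(D_B)$.

Take the union of the components of one length $L$, with one value of $\varepsilon$. By \eqref{e-phi}, it has degree $O(R)$, and $v(\xi)=\pm L+O(R)$ on it for $R\le\rho_k\le2R$. Let $Y=\xi(\lambda_0+\sum\lambda_i\mathsf T_i)$ with generic units $\lambda_i$. Over $y_{k,R}$ and $y_{k,2R}$,
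\[
v(Y(x)-Y(x'))=\min\big(v(\xi(x)),v(\xi(x'))\big)+\sep(x,x').
\]
So the valuation of the discriminant of $Y$ changes by $j^{o(1)}$ between these two points. Hence this length contributes $j^{o(1)}$ over the disc $\rho_k\ge2R$.

\emph{Most necks are smooth.} Let $\mathscr N$ be a neck of length $L$. Suppose that $s(B,k)\le0$ for all the blocks at positions $\pm L+O(r^2)$. These blocks then have $v(D_B)\le\Omega$ at $y_{k,R}$.

Let $h$ be one of the $\mathsf T_i$, or a multiple of $\phi$ by a constant of valuation $L+O(r^2)$, chosen so that $|h|\le1$ on these blocks over the annulus. The coefficients of the characteristic polynomial of $h$ are bounded by $1$ on the annulus. At $y_{k,R}$ they are therefore within $p^{-R/2}$ of constants. So there is a constant monic polynomial $f$ of degree $O(r^2)$ with $v(f(h))\ge R/2$ on the boundary of $\mathscr N$, and hence on all of $\mathscr N$. Since $\mathscr N$ is connected, $h$ maps it into one disc of radius $p^{-cR/r^2}$.

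Let $x,x'\in\mathscr N$ lie over $y_{k,R}$, at positions of the same sign. Then $\phi(x)/\phi(x')$ is within $p^{-R}$ of $(U(x)/U(x'))^{\pm1}$. So $\sep(x,x')\ge cR/r^2>\Omega$, which forces $x=x'$. Thus $\mathscr N$ has degree $2$.

Let $\xi^2-a\xi+a'=0$ be the characteristic equation of $\xi$. Here $a'$ is a unit of valuation $0$, and $v(a)<0$ at $y_{k,R}$. The norm of $\xi-\xi^{-1}$ is $((a'+1)^2-a^2)/a'$, and it is a unit times $(w-w_k)^2$. So $a^2-4a'$ also has exactly two zeros. If they coincided, the normalization of $\mathscr N$ would be two discs, and $v(\xi)$ would be $0$ on each. So the zeros are simple and $\mathscr N$ is smooth.

For each $k$, at most $2+O(r^2)\#\{B:s(B,k)>0\}$ lengths escape the last step. Summing over $k$ and using \eqref{e-sum} completes the proof.
\end{proof}

\section{Global theory}\label{s-global}

\subsection{Approximation by Hecke operators}

\begin{ppn}\label{approx}
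There are $\alpha$ and $c$ with the following property. Let $h_1,\dots,h_t$ be analytic functions on the normalization of $\sC$, bounded by $1$. Let $T=T_\ell-a$ with $\ell\nmid Mp$ and $a\in\cO$. For large $r$ there are $G_1,\dots,G_t\in\T\ps U$, and a polynomial $\Phi\in\Lambda[T]$ of order at most $j^{1/2+o(1)}$ in the power series ring $\cO\ps{w,T}$, such that
\[
v\big((G_i-\Phi h_iU^\alpha)(x)\big)\ge cj
\]
for all $x\in\sE^+$ over $\eta$ of slope at most $cj$.
\end{ppn}

\begin{proof}
Let $d=\lceil\sqrt j\rceil$. Consider the polynomials $\Phi\in\Lambda[T]$ of degree $<d$ for which every $\Phi h_i$ vanishes in $\mathcal Q$. They form a submodule of $\Lambda^d$ whose quotient is finite flat over $\cO$. This submodule is therefore free of rank $d$. By Proposition \ref{count}, its determinant has valuation at most $j^{1+o(1)}$ at $\eta$. So some basis vector $\Phi$ has a coefficient of valuation at most $j^{1/2+o(1)}$ at $\eta$. This $\Phi$ has the required order.

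Fix $h=h_i$. For admissible $n\in[j,p^4j]$, the function
\[
S_n(b)=a_1\big(\Phi hU^\alpha\pi_{[0,n)}b\big)
\]
is analytic on $\sA_n$, by the choice of $\Phi$. By \eqref{e-lagrange} and Lemma \ref{proj}, the contribution of a short block $B=[n_1,n_2)$ has valuation at least
\begin{equation}\label{e-block}
(\alpha-\alpha_0)v_y(\sigma_{n_1})-O(n_2)-\tau|b|-v_y(D_B),
\end{equation}
at any $y$ to which that lemma applies. By \eqref{e-sigma}, we can choose $\alpha$, independently of $r$, so that the first two terms add up to at least $(2+\tau)n_1-O(1)$. Summing over minimal blocks and using Lemma \ref{harnack}, we get
\begin{equation}\label{e-S}
v_\eta(S_n(b))\ge-\tau|b|-j^{o(1)},\qquad v_\partial(S_n(b))\ge-j^{o(1)} .
\end{equation}

Let $\sV_n\subset\sB\cap\sA_n$ be the affinoid where $\rho_k\le\min(r,|k-2n|/16)$ for all $k\in\cK_n$. These affinoids cover $\sB_r$, by Lemma \ref{good}. They also cover each $\sD_k$. Indeed, there are integers good at $y_{k,r}$ in both $[j,2j]$ and $[p^3j,2p^3j]$, and one of the two has $k\notin\cK_n$.

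The Shilov boundary of $\sV_n\cap\sV_{n'}$ consists of points $y_{k,\rho}\in\sB_r$ at which $n$ and $n'$ are good. At such a point, divide $[n,n')$ into short blocks with good endpoints. For $|b|\le j$, the bound \eqref{e-block} and Lemma \ref{harnack} give $v(S_n(b)-S_{n'}(b))>j$ there. The same then holds on the whole intersection.

On a closed disc, the sheaf of functions of valuation $>j$ has no $H^1$ \cite[Theorem 3.15]{vdP}. So there is an analytic function on $\sB$ that is within $p^{-j}$ of $S_n(b)$ on each $\sV_n$.

Fix one $n$. Expand $S_n(b)$ on the halo as a Laurent series in $w$, and let $S^+(b)$ be the part with nonnegative exponents. At $\eta$, the function $S_n(b)$ is within $p^{-j}$ of a polynomial. Hence $v_\eta(S_n(b)-S^+(b))\ge j$. By \eqref{e-S}, after multiplying $\Phi$ by $p^{j^{o(1)}}$, we have $S^+(b)\in\Lambda$ for all $|b|\le j$. Put
\[
G_i=\sum_{|b|\le j}S^+(b)\,G_b .
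\]
If $x$ lies over $\eta$ and below $n$, then $(\Phi hU^\alpha)(x)=\sum_bS_n(b)G_b(x)$. By Lemma \ref{coord} and \eqref{e-S}, the terms with $|b|>j$ have valuation at least $\tau j-j^{o(1)}-O(1+v(U(x)))$. The proposition follows.
\end{proof}

\subsection{A zero estimate}

Fix a component $X$ of $\sX$ and a normal irreducible finite cover $Y^0\to X^0$. Put $\sY=Y^0\times\sW$, and map it to $\sX$ by $(y,\chi)\mapsto V_y\otimes\chi$. It is the generic fiber of a finite $\T$-algebra $A$. By a \emph{curve} we mean a one-dimensional irreducible component of $\sE^+\times_\sX\sY$. A curve is finite and surjective over a component of $\sE^+$, so Corollary \ref{dense} applies to it.

The Sen polynomial varies analytically on the normal space $Y^0$, by \cite{Se} and \cite[Lemma 7.8.11]{BC}. Write its roots as $\pm\sqrt{\mathfrak s(y)}$, and put $\mathrm{wt}\,\chi=\log\chi(u)/\log u$. The locus in $\sY$ with a vanishing Sen weight is
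\[
\sZ=\{(y,\chi):(\mathrm{wt}\,\chi)^2=\mathfrak s(y)\}.
\]
Over a connected affinoid in $Y^0$, it is a disjoint union of finite flat covers. So each of its components has dimension $\dim Y^0\le2$ and has Zariski dense image in $Y^0$.

Classical points are dense in every curve $C$, so $C$ maps into $\sZ$. Let $Z_C$ be the smallest closed analytic subset of $\sZ$ that contains the image. It is irreducible.

\begin{ppn}\label{zero}
The space $Z_C$ has dimension $2$, so it is a component of $\sZ$. Let $Z_0\subset Z_C$ be an affinoid, let $J$ be large, and let $G\in A$. Suppose that $v(G(x))\ge J$ at all points $x\in C$ over $\eta$ with slope in $[J,2J]$. Then $v(G)\ge cJ/\log^2J$ on $Z_0$, with $c$ independent of $J$ and $G$.
\end{ppn}

\begin{proof}
The points of $C$ over $\eta$ have bounded degree over the discretely valued field of $\eta$. So the radical of $A$ has valuation at least $c$ at all of them. Enlarging $Z_0$, we may assume that it contains their images.

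Use generators of the radical to embed $Z_C$ in an open unit polydisc, and intersect it with a slightly smaller open polydisc. The normalization of $Z_C$ is connected. So if the radius is close enough to $1$, then $Z_0$ lies in one irreducible component of this intersection. That component is the generic fiber of a complete local domain $\cR$ of dimension $1+\dim Z_C$ \cite[Theorem 2.3.1]{Con}. The maximal ideal $\mathfrak m$ of $\cR$ has valuation at least $c$ on $Z_0$.

By Corollary \ref{dense}, there is a set $\Sigma$ of at least $cJ/\log^2J$ points of $C$ over $\eta$, with slopes in $[J,2J]$, in distinct minimal blocks. Let $B$ be the block of $x\in\Sigma$. For $x'\in\Sigma$, the sum
\[
\sum_ba_1(U^{\alpha_0}\pi_Bb)\,G_b(x')
\]
is $U(x)^{\alpha_0}$ if $x'=x$, and is $0$ otherwise. By Lemmas \ref{coord} and \ref{proj}, the terms with $|b|$ beyond a large multiple of $J$ are negligible. The other coefficients have valuation at least $-O(J)$.

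So the integral span of the vectors $(G_b(x))_{x\in\Sigma}$ contains $p^{O(J)}$ times the standard lattice. Choose $|\Sigma|$ of the $G_b$ that form a basis of this span. Let $\mathfrak a\subset A\ps U$ be the ideal of elements of valuation at least $c_1J$ on $\Sigma$, where $c_1$ is a large integer. A $\Lambda$-linear combination of the chosen $G_b$ lies in $\mathfrak a$ only if all its coefficients have $v_\eta\ge J$. So $A\ps U/\mathfrak a$ has length at least $|\Sigma|J^2/2$.

The ideal $\mathfrak a$ contains $U^{c_1}$. It also contains every element of $A$ that maps into the ideal $(G^{c_1},\mathfrak m^{\lceil c_2J\rceil})$ of $\cR$, for a suitable $c_2$. Therefore
\[
\operatorname{length}\cR/(G^{c_1},\mathfrak m^{\lceil c_2J\rceil})\ge cJ^3/\log^2J .
\]
Taking $G=0$ shows that $\dim\cR=3$.

Now let $G$ be nonzero in $\cR$. Write $\cR$ as a finite extension of $\cR_0=\cO\ps{t_1,t_2}$, and let $\mathrm NG\in G\cR\cap\cR_0$ be the norm of $G$. The length above is $O(J^2\ord_{\cR_0}\mathrm NG)$. The order of $\mathrm NG$ is a fixed linear combination of divisorial valuations of $G$ centered at $\mathfrak m$. By the theorem of Izumi and Rees \cite{Re}, on a complete local domain each such valuation is at most a constant times $\ord_{\mathfrak m}$. Hence $\ord_{\mathfrak m}G\ge cJ/\log^2J$.
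\end{proof}

\subsection{Irreducibility of the Sen locus}\label{s-sen}

Call a point of $\sX$ \emph{bad} if it is singular, or if $\sY\to\sX$ fails to be \'etale above it. The bad locus is nowhere dense, stable under twisting, and cut out by an ideal of $\T$. Apply Proposition \ref{zero} to the normalization of each component of $\sX$. It shows that no component of $\sE^+$ maps into the bad locus.

A nonzero bounded function on $\sA_n$, defined over $E$, has finitely many zeros in the halo. Taking norms, we see that only finitely many halo points of $\sE^+$ of bounded height are bad.

Call a point of $\sE^+\times_\sX\sY$ \emph{regular} if it is not bad and $\mathrm{wt}\,\chi\ne0$. A regular point lies on at least one curve, and on exactly one component of $\sZ$. The operations (C2) and (C3) act on such points, by twisting $\chi$.

\begin{ppn}\label{sen}
If a curve $C$ lies over the component $Y$ of $\sY$, then $Z_C=\sZ\cap Y$. Every element of $A$ that vanishes on $C$ vanishes on $Y$.
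\end{ppn}

\begin{proof}
Let $\mu_{p^\infty}\subset\sW^0$ act on $\sZ$ by twisting, and let $\iota$ invert the $\sW^0$-part of $\chi$. Together they act transitively on the fibers of $\sZ\cap Y\to Y^0$. So they act transitively on the components of $\sZ\cap Y$. We show that they preserve $Z_C$.

\emph{Twists.} Let $\Xi$ be the set of all the $Z_C$. A curve $C$ meets infinitely many minimal blocks $[n,n')$. In each, take a point of weight $(n'/p,\psi)$, with $\psi$ of conductor $p^2$. The twins of these points have height at most $3p$ and have distinct weights, so one of them is regular. Hence $Z_C=\psi Z_{C'}$, where $C'$ is one of the finitely many curves that have a halo point of height at most $3p$. So $\Xi$ is finite.

Now prescribe any nontrivial $\sW^0$-part for $\psi$, and fix a minimal block that $C$ meets. For large $k$, its points of weight $(k,\psi)$ are classical and regular. Their twins show that $\psi^{-1}Z_C\in\Xi$. So the orbit of $Z_C$ under $\mu_{p^\infty}$ is finite. As this group is divisible, it preserves $Z_C$.

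\emph{The involution.} Suppose that $\iota Z_C\ne Z_C$. Fix a minimal block $B$ that $C$ meets, with heights greater than $9p$. Let $\psi$ have large conductor, and let $x\in C$ be a point of $B$ of weight $(0,\psi)$. Then $x$ is not bad.

Let $k$ be a large multiple of $p-1$ that is $p$-adically close to $0$. Pass through the weights
\[
(0,\psi)\leadsto(-k,\psi)\xrightarrow{\theta^k}(k,\psi)\leadsto(2k,\psi)\xrightarrow{\rm twin}(2k,\psi^{-1})\leadsto(k,\psi^{-1})\xrightarrow{\rm twin}(k,\psi).
\]
Each arrow $\leadsto$ is a motion along a curve, inside one minimal block. Minimal blocks have bounded degree, and the elements of $A$ are bounded by $1$. By continuity of roots, each motion can be chosen to move the image in $\sY$ by an amount that tends to $0$ with $k$. So all the points after $x$ are regular.

The three motions change heights by less than $9p$ in total. Up to this error, the slope $s$ of $x$ becomes $s+k$, then $k-s$, and then $s$. In particular both twins exist. On points of weight $(-k,\psi)$, twisting by $z^k$ agrees with $\iota$ up to an element of $\mu_{p^\infty}$. The two twists by $\psi^{\mp1}$ cancel.

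So the last point lies on a curve with closure $\iota Z_C$, and its height is within $9p$ of $B$. Its image in $\sY$ tends to that of $x$ as $k$ tends to $0$.

Let $X_i$ be topological generators of $A$. Over the halo, form
\[
\prod_{x,x'}\ \sum_i\lambda_i\big(X_i(x)-X_i(x')\big).
\]
Here $x$ runs over the points of $C$ in $B$. The point $x'$ runs over the points of the curves with closure $\iota Z_C$ that are below a fixed large admissible integer. The coefficients of this polynomial in the $\lambda_i$ are bounded analytic functions. We have shown that they vanish at $(0,\psi)$ for infinitely many $\psi$, so they vanish identically.

Thus over every halo weight, $C$ has a point in $B$ that lies on $\iota Z_C$. But only countably many halo points of $C$ in $B$ are not regular. This contradiction proves the first claim.

For the second claim, such an element is bounded on each disc $Y\cap(\{y\}\times\sW)$, and it has infinitely many zeros there.
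\end{proof}

\subsection{Proof of the main theorem}\label{s-proof}

\begin{proof}[Proof of Theorem \ref{main}]
We show that a component $Y$ of $\sY$ carries at most one curve. Suppose that it carries two, $C_1\ne C_2$. By Proposition \ref{sen}, both have closure $Z=\sZ\cap Y$.

Replace $A$ by the domain that corresponds to $Y$, and let $A'$ be the image of $\T$ in it. Choose $\vartheta\in A$ that generates the extension of fraction fields and has minimal polynomial $f\in A'[t]$. Let $\mathbf e$ be $1$ on $C_1$ and $0$ on the other curves over $Y$.

Each curve is Zariski dense in $\operatorname{Spec}A$, by Proposition \ref{sen}. So Lagrange interpolation gives
\[
f'(\vartheta)\,\mathbf e=\sum h_i\vartheta^i ,
\]
where the $h_i$ are analytic and bounded by $1$ on the normalizations of the components of $\sE^+$ under these curves. Extend them by zero to the normalization of $\sC$.

Choose $T=T_\ell-a$ in the maximal ideal of $A$ so that $(w,T)\colon Z\to\mathbb A^2$ is \'etale at some point where $f'(\vartheta)\ne0$. Let $Z_0\subset Z$ be an affinoid that contains a neighborhood of this point, and the images of all the points of $C_1$ and $C_2$ over $\eta$.

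Apply Proposition \ref{approx}, and put $G=\sum G_i\vartheta^i\in A\ps U$ and $\Psi=\Phi f'(\vartheta)\in A$. At points over $\eta$ of slope at most $cj$, we have
\[
v(G-\Psi U^\alpha)\ge cj\ \text{ on }C_1,\qquad v(G)\ge cj\ \text{ on }C_2 .
\]

Let $\sum H_aU^a$, with $H_a\in A$, be either of these two series. We claim that $v(H_a)\ge j^{1-o(1)}$ on $Z_0$ for $0\le a\le\alpha$. Suppose that $H_0,\dots,H_{a-1}$ have valuation at least $J'$ on $Z_0$, where $J'=j^{1-o(1)}$ and $J'\le cj$. Put $J=J'/(2\alpha+2)$. At the points of the relevant curve with slope in $[J,2J]$,
\[
v(H_a)\ge\min(J'-2aJ,\ J)=J .
\]
Proposition \ref{zero} now gives the claim for $H_a$.

Comparing the coefficients of $U^\alpha$ in the two series, we find that $v(\Psi)\ge j^{1-o(1)}$ on $Z_0$. Hence $v(\Phi)\ge j^{1-o(1)}$ on a fixed small polydisc in the variables $(w,T)$. But the supremum valuation of a power series on such a polydisc, that is, the least valuation it takes there, is at most a constant times its order. The order of $\Phi$ is at most $j^{1/2+o(1)}$. This is a contradiction for large $r$.

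Now take $Y^0$ to be the normalization of $X^0$. We see that at most one component of $\sE^+$ maps into $X$. There is at least one. Indeed, $X$ has a classical point of level $N$ that lies on no other component of $\sX$, and this point has a $p$-stabilization of positive slope. No component of $\sE^+$ maps into two components of $\sX$, since none maps into the bad locus. This proves (1). Part (2) follows on replacing $Y^0$ by its normalization.
\end{proof}

\subsection{Consequences}

\begin{cor}
For $p\ge11$ and every tame level $N$, the following hold.
\begin{enumerate}
\item The eigencurve $\sE$ has finitely many irreducible components.
\item Every cuspidal Coleman family of positive slope is Zariski dense in an irreducible component of $\operatorname{Spec}\T$.
\item Let $f$ be a non-CM cuspidal eigenform of level $N$ and weight at least $2$ that is not ordinary at $p$. Then its two $p$-stabilizations lie on the same irreducible component of $\sE$.
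\item Let $\bar\rho$ be an absolutely irreducible residual representation occurring in $\T$, whose deformation problem is unobstructed. Then the $\bar\rho$-part of $\sE^+$ is irreducible.
\end{enumerate}
\end{cor}

\begin{proof}
Part (1) holds because $\T$ is Noetherian and the ordinary locus is finite over weight space. Part (2) is contained in Proposition \ref{sen}.

By Theorem \ref{main} and Proposition \ref{zero}, every component of $\sX$ has dimension $3$. So the point $f$ is smooth, by Lemma \ref{dim}, and lies on only one component. This gives (3).

In (4), the local factor of $\T$ is a quotient of dimension $4$ of a power series ring in three variables over $\cO$. It is therefore equal to that ring.
\end{proof}

\begin{rem}
In \cite[Example 4.5]{Po1} the eigencurve is pictured as the resolution of the infinite fern at its double points. Theorem \ref{main} says that, away from the ordinary locus, this resolution is a single curve on each component of $\sX$. Anything that is constant along irreducible components of $\sE^+$, such as the generic rank of the Selmer sheaf of \cite{KPX,Po2}, is therefore an invariant of the component of $\sX$. It does not depend on the form, the slope or the refinement from which one starts.
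\end{rem}

\begin{rem}
The hypothesis $p\ge11$ enters through the numerical estimates in Proposition \ref{cut} and Lemma \ref{good}. We expect the theorem to hold for smaller primes, but we have not proved it.
\end{rem}

\begin{thebibliography}{LTXZ}
\small
\bibitem[BC]{BC} J. Bella\"iche and G. Chenevier, \emph{Families of Galois representations and Selmer groups}, Ast\'erisque 324 (2009).
\bibitem[BP]{BP} J. Bergdall and R. Pollack, Slopes of modular forms and the ghost conjecture, arXiv:1611.03804.
\bibitem[BrP]{BrP} C. Breuil and V. Pa\v sk\=unas, Towards a modulo $p$ Langlands correspondence for $\GL_2$, Mem. Amer. Math. Soc. 216 (2012).
\bibitem[Ch]{Ch} G. Chenevier, Repr\'esentations galoisiennes automorphes et cons\'equences arithm\'etiques des conjectures de Langlands et Arthur, arXiv:1307.5170.
\bibitem[Co1]{Co1} R. Coleman, $p$-adic Banach spaces and families of modular forms, Invent. Math. 127 (1997).
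\bibitem[Co2]{Co2} R. Coleman, Classical and overconvergent modular forms of higher level, J. Th\'eor. Nombres Bordeaux 9 (1997).
\bibitem[CM]{CM} R. Coleman and B. Mazur, The eigencurve, in \emph{Galois representations in arithmetic algebraic geometry}, Cambridge, 1998.
\bibitem[Con]{Con} B. Conrad, Irreducible components of rigid spaces, Ann. Inst. Fourier 49 (1999).
\bibitem[DY]{DY} H. Diao and Z. Yao, The halo conjecture for $\GL_2$, preprint, 2023.
\bibitem[GM]{GM} F. Gouv\^ea and B. Mazur, On the density of modular representations, in \emph{Computational perspectives on number theory}, AMS, 1998.
\bibitem[HN]{HN} S. Hattori and J. Newton, Irreducible components of the eigencurve of finite degree are finite over the weight space, arXiv:1701.05721.
\bibitem[KPX]{KPX} K. Kedlaya, J. Pottharst and L. Xiao, Cohomology of arithmetic families of $(\varphi,\Gamma)$-modules, J. Amer. Math. Soc. 27 (2014).
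\bibitem[KR]{KR} I. Kiming and N. Rustom, Eisenstein series, $p$-adic modular functions, and overconvergence, arXiv:2010.01325.
\bibitem[LTXZ]{LTXZ} R. Liu, N. X. Truong, L. Xiao and B. Zhao, Slopes of modular forms and geometry of eigencurves, arXiv:2302.07697.
\bibitem[LWX]{LWX} R. Liu, D. Wan and L. Xiao, The eigencurve over the boundary of weight space, Duke Math. J. 166 (2017).
\bibitem[NT1]{NT1} J. Newton and J. Thorne, Adjoint Selmer groups of automorphic Galois representations of unitary type, J. Eur. Math. Soc. 25 (2023).
\bibitem[NT2]{NT2} J. Newton and J. Thorne, Symmetric power functoriality for holomorphic modular forms, Publ. Math. IH\'ES 134 (2021).
\bibitem[Po1]{Po1} J. Pottharst, Triangulordinary Selmer groups, arXiv preprint, 2008.
\bibitem[Po2]{Po2} J. Pottharst, Analytic families of finite-slope Selmer groups, Algebra Number Theory 7 (2013).
\bibitem[PX]{PX} J. Pottharst and L. Xiao, On the parity conjecture in finite-slope families, arXiv:1410.5050.
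\bibitem[vdP]{vdP} M. van der Put, Cohomology on affinoid spaces, Compositio Math. 45 (1982).
\bibitem[Re]{Re} D. Rees, Izumi's theorem, in \emph{Commutative algebra}, MSRI Publ. 15, Springer, 1989.
\bibitem[Se]{Se} S. Sen, The analytic variation of $p$-adic Hodge structure, Ann. of Math. 127 (1988).
\bibitem[Wan]{Wan} D. Wan, Dimension variation of classical and $p$-adic spaces of modular forms, Invent. Math. 133 (1998).
\bibitem[Wang]{Wang} L. Wang, The local and global ghost theorems in the non-generic case, arXiv:2609.16714.
\end{thebibliography}

\end{document}
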